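\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newtheorem*{thm}{Theorem}

\begin{document}
\title[Aspherical 4-manifold groups]
{Aspherical 4-manifold groups are not quasi-isometrically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $PD_4$-group which is quasi-isometric to the fundamental group
of a closed aspherical smooth 4-manifold, although none of its subgroups of finite index
is the fundamental group of a closed aspherical topological manifold.
\end{abstract}

\maketitle

Two groups are virtually isomorphic if they become isomorphic
on passing to subgroups of finite index and factoring out finite normal subgroups.
A class of groups is {\it quasi-isometrically rigid\/} if every finitely generated group
which is quasi-isometric to a member is virtually isomorphic to a member.
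The fundamental groups of closed aspherical $n$-manifolds form such a class when $n\leq3$.
(See \cite{HL} for this and for its long history.)
When $n\geq6$ Bartels, L\"uck and Weinberger have shown that membership of this class
is a quasi-isometry invariant of torsion free hyperbolic groups \cite{BLW}.
The general question, posed for orbifolds, is among the problems in \cite{Ka}.

Poincar\'e duality is a quasi-isometry invariant of groups with finite classifying spaces \cite{Ge}.
For such groups rigidity would therefore follow from Wall's conjecture,
that finitely presentable $PD_n$-groups are the groups of closed aspherical manifolds.
A counter-example to this conjecture, with $n=4$, has recently been given in \cite{Op}.
That theorem does not decide the question of rigidity, for which it would be enough
to know the {\it virtual\/} form of the conjecture, that each such group has a subgroup
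of finite index which is the group of a closed aspherical manifold.
We shall show that rigidity and the virtual conjecture both fail in dimension 4.
The following is Theorem 10, in \S5:

\smallskip
{\it There is a finite aspherical $PD_4$-complex whose group $\Gamma$
is quasi-isometric to the group of a closed aspherical smooth $4$-manifold,
and such that no subgroup of finite index in $\Gamma$ is the group of
a closed aspherical topological manifold, or even of a closed aspherical ENR homology manifold.}
\smallskip

We start from the unsolvable surgery problem of the preprint \cite{Op},
which we quote without proof.
An argument of Krushkal \cite{Kr} converts this into an unsolvable problem,
with free fundamental group $F$, which has a solvable double cover.
We build this into two aspherical $PD_4$-complexes by reflection.
(Mess used reflection in a similar way to obtain $PD_n$-groups
which are not residually finite \cite{Me}.)
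The two complexes differ only in the genus of an auxiliary surface,
and this is invisible to quasi-isometries.
In genus 1 the solvable double cover appears in a finite covering space,
while in genus 0 the group $F$ lies in every subgroup of finite index.

It remains to show that in the latter case a manifold model for a finite covering space
would solve the surgery problem.
A step of this kind is made in \cite{Op}, for a chamber with free fundamental group,
by means of stable surgery and gropes.
We shall instead glue two noncompact manifolds together at infinity,
in the manner of Ancel and Guilbault \cite{AG}, and then resolve the result.

\section{notation and quoted results}

Manifolds are topological unless otherwise stated,
and $\widetilde{X}$ is the universal cover of $X$.
Let $Y$ be a finite polyhedron and $N$ a subpolyhedron which is a closed 3-manifold.
A {\it filling\/} of $(Y,N)$ is a compact 4-manifold with boundary $N$,
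together with a homotopy equivalence to $Y$ which is the identity on $N$.
(Such a map is a homotopy equivalence {\it rel\/} $N$.)
The next result is Proposition 2.1 of \cite{Op}.

\begin{thm}
There is a compact oriented smooth $4$-manifold $D$,
homotopy equivalent to a wedge of circles and $2$-spheres, with the following properties.
The module $\pi_2(D)$ has a hyperbolic basis, represented by framed immersed spheres
with vanishing self-intersection numbers.
If $D^*$ is obtained from $D$ by attaching $3$-cells along this basis
then $(D^*,\partial{D})$ has no filling.
\end{thm}

(The statement in \cite{Op} is for oriented fillings.
It is also shown there that $\partial{D}$ is connected and that
$\pi_1(\partial{D})$ maps onto $\pi_1(D)$, so any filling would be orientable.)

An ENR is a Euclidean neighbourhood retract.
It is a {\it homology $n$-manifold\/} if it has the local homology of $\mathbb{R}^n$ at each point.
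A closed subset $B$ of a compact ENR $A$ is a {\it $\mathcal{Z}$-set\/}
if there is a homotopy $h_t$ of the identity of $A$ with $h_t(A)\cap{B}=\emptyset$ for all $t>0$.
This is a local condition, and deleting $B$ from an open subset of $A$
does not change its homotopy type.
We need four further results.

\begin{enumerate}
\item(the Burger--Mozes groups \cite{BuM})
{\sl There is a finite square complex which is covered by a product of two regular trees
and whose fundamental group is infinite and simple.}

\item(the $\mathcal{Z}$-set criterion; Proposition 2.1 of \cite{BeM})
{\sl Let $B$ be a closed, nowhere dense subset of a finite dimensional compact metric space $A$,
such that $A\setminus{B}$ is an ENR.
Suppose that each neighbourhood $O$ of each point of $B$ contains a neighbourhood $O'$
with $O'\setminus{B}$ contractible in $O\setminus{B}$.
Then $A$ is an ENR and $B$ is a $\mathcal{Z}$-set.}

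\item(the local Hurewicz theorem)
{\sl A finite dimensional compact metric space which is locally $1$-connected and
cohomologically locally connected over $\mathbb{Z}$ is an ENR.}

\item(Quinn's Theorem)
{\sl Let $A$ be a compact connected ENR and $N\subset{A}$ a nonempty closed $3$-manifold
with an open neighbourhood $N\times[0,1)$.
If $A\setminus{N}$ is a homology $4$-manifold then there is a compact $4$-manifold
with boundary $N$ which is homotopy equivalent to $A$ rel $N$.}
\end{enumerate}

For (3) see \cite{Hu}, and Chapter V of \cite{Br} for the passage
from cohomological to homological local connectedness.
In (4) the space $A\setminus{N}$ is connected and has manifold points, so has index 1.
Hence it is the cell-like image of a 4-manifold, by Theorem 1.1 of \cite{Q2}.
Cell-like maps of 4-manifolds are limits of homeomorphisms (see \S2.6 of \cite{Q1}),
so we may take the map to be a homeomorphism over $N\times(0,1)$, and then restore $N$.
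The result is a cell-like map of compact ENRs, and thus a homotopy equivalence.

We refer to \cite{BH} and \cite{Sa} for CAT(0) spaces and cube complexes,
and to \cite{Da} for Coxeter groups and the reflection construction.

\section{two $PD_4$-complexes}

The double cover in our first lemma is due to Krushkal \cite{Kr},
whose argument we recall.

\begin{lemma}
There is a pair $(Y,N)$ with no filling, such that $Y$ is aspherical,
$F=\pi_1(Y)$ is free, $N$ is connected and orientable, and $\pi_1(N)$ maps onto $F$.
Moreover, there is an epimorphism $\phi:F\to\{\pm1\}$ for which the associated double cover
$(Y_\phi,N_\phi)$ has a smooth filling $E$.
\end{lemma}

\begin{proof}
We apply the standard reduction to canonical surgery problems.
(See \cite{CF}, and \S\S2.3, 5.1 and 12.3 of \cite{FQ}.)
This shows that the hyperbolic planes in $\pi_2(D)$ are carried by disjoint submanifolds $P_i$,
each of which is a thickened transverse pair of capped surfaces.
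Thus the spine of $P_i$ consists of two closed surfaces which meet in one point,
with framed caps attached along a symplectic basis of curves on each.
The interior of a cap misses the surfaces and the other caps, but may have double points.
The manifold $P_i$ is homotopy equivalent to a wedge of two 2-spheres
and one circle for each double point.

Let $Y_i$ be obtained by attaching 3-cells along these two spheres.
If every $(Y_i,\partial{P_i})$ had a filling then substituting these for the $P_i$
would give a filling of $(D^*,\partial{D})$.
Hence there is a $P=P_i$ for which $(Y,N)=(Y_i,\partial{P_i})$ has none.
Since the spine has codimension 2, $N$ is connected and $\pi_1(N)$ maps onto $F$.
There is at least one double point, for otherwise $P$ would be a punctured $S^2\times{S^2}$.

Let $\phi$ send each double point loop to $-1$.
The double cover $P_\phi$ contains two embedded copies of the capped pair,
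which meet only where the two lifts of a single cap cross.
The caps of the first surface fall into two dual families.
Compress one lift of this surface along the first family,
and the other lift along the second.
This gives two disjoint embedded framed spheres.
Compressing the lifts of the second surface gives geometric duals for these,
and the four spheres form a basis of $\pi_2(P_\phi)$.
Surgery on the first two therefore preserves the fundamental group
and makes the universal cover acyclic.
The resulting manifold $E$ is a filling of $(Y_\phi,N_\phi)$.
\end{proof}

Let $x_1,\dots,x_m$ be a basis for $F$.
Let $H$ be the union of $N\times[0,1]$ with an orientable 1-handle attached to $N\times\{1\}$,
and glue $H$ to $Y$ along $N\times\{0\}$.
Then $\pi_1(Y\cup{H})=F*\langle{y_0}\rangle$ is free,
with basis $y_0,\dots,y_m$, where $y_j=x_jy_0$ for $j\geq1$.
Choose disjoint solid tori in $\partial{H}\setminus{N}$
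whose cores represent $y_0,\dots,y_m$.

Fix a square complex as in (1), and an embedded cycle of horizontal edges in it.
This cycle is locally convex, and after subdividing we may assume that its length $\ell$ is even.
Let $J$ be an orientable 4-dimensional handlebody, with handles of index $\leq2$,
which is homotopy equivalent to the square complex.
Choose a solid torus in $\partial{J}$ whose core represents the cycle.

Let $\Sigma$ be a pair of pants, and let $\Sigma'$ be the 3-fold cyclic cover
in which each boundary circle has connected preimage.
Then $\Sigma'$ has genus 1.
We denote the boundary circles of either surface by $c_0,c_1,c_2$.
We parametrize them by $\mathbb{R}/\mathbb{Z}$, with the boundary orientation,
so that the covering restricts to $t\mapsto3t$ on each,
and we use the parameters to identify $\partial\Sigma$ with $\partial\Sigma'$.
Fix a disc $D^2$ in the torus $\mathbb{T}^2$.

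For each $0\leq{j}\leq{m}$ take one copy of $\Sigma\times\mathbb{T}^2$ and two copies of $J$.
Glue $c_0\times{D^2}$ to the $j$th solid torus in $\partial{H}$,
and glue $c_1\times{D^2}$ and $c_2\times{D^2}$ to the solid tori in the two copies of $J$.
Let $K$ be the union of $Y$, $H$ and all these pieces.
Then $K$ is the union of $Y$ with a compact 4-manifold,
whose boundary consists of $N$ and a closed 3-manifold which we call $\partial{K}$.
The pieces are aspherical and the solid tori are $\pi_1$-injective, so $K$ is aspherical.
Let $K'$ be built in the same way from $\Sigma'$,
and let $G=\pi_1(K)$ and $G'=\pi_1(K')$.
Note that $\partial{K'}=\partial{K}$.

Let $L$ be a flag triangulation of $\partial{K}$, with vertex set $S$.
The {\it mirror\/} of $s\in{S}$ is its closed star in the barycentric subdivision.
Let
\[
X=((\mathbb{Z}/2\mathbb{Z})^S\times{K})/\!\sim,
\]
where $(a,x)\sim(as,x)$ if $x$ is in the mirror of $s$.
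Define $X'$ similarly, and let $\Gamma=\pi_1(X)$ and $\Gamma'=\pi_1(X')$.
Each of these finite complexes is the union of a compact PL 4-manifold with copies of $Y$.
They retract onto $K$ and $K'$, respectively.

We recall the description of $\widetilde{X}$ from Chapter 11 of \cite{Da}.
Let $\widehat{L}$ be the preimage of $L$ in $\widetilde{K}$,
with vertex set $\widehat{S}$,
and let $W$ be the right-angled Coxeter group of the flag complex $\widehat{L}$.
Then $\widetilde{X}=(W\times\widetilde{K})/\!\sim$,
and $\Gamma$ is a subgroup of finite index in $W\rtimes{G}$ which contains $G$.
If $w\not=1$ the chamber $w\widetilde{K}$ meets the other chambers of no greater word length
in the union of its mirrors indexed by the vertices of a simplex, and this union is contractible.
In particular, $X$ is aspherical, and so $\Gamma$ is torsion free.
The same holds for $X'$.

\begin{lemma}
Let $X$ and $X'$ be as above. Then
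\begin{enumerate}
\item
every subgroup of finite index in $\Gamma$ contains $F$;
\item
$X'$ has a finite covering space which is homotopy equivalent to a closed smooth $4$-manifold.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism from $\Gamma$ to a finite group kills each copy of $\pi_1(J)$,
and so kills $c_1$ and $c_2$ in each copy of $\Sigma$.
Since $\Sigma$ is planar it also kills $c_0$.
Thus it kills every $y_j$, and (1) follows.

We define a homomorphism from $G'$ to the quaternion group $Q(8)$.
On $F*\langle{y_0}\rangle$ it is $\phi$, extended by $\phi(y_0)=1$,
with values in the centre $\{\pm1\}$.
It is trivial on the copies of $\pi_1(J)$ and $\pi_1(\mathbb{T}^2)$.
On the $j$th copy of
\[
\pi_1(\Sigma')=\langle{u,v,c_0,c_1,c_2}\mid{c_0c_1c_2=[u,v]}\rangle
\]
it sends $c_0$ to $\phi(y_j)$, $c_1$ and $c_2$ to 1,
and $u$ and $v$ to elements with commutator $\phi(y_j)$.
These definitions agree on the edge groups.
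Compose this homomorphism with the retraction of $\Gamma'$ onto $G'$.
In the finite covering space of $X'$ associated to the kernel
every component of the preimage of a copy of $Y$ is a copy of $Y_\phi$.
Replacing each of these by $E$ gives a closed PL 4-manifold of the same homotopy type,
and PL 4-manifolds are smoothable.
\end{proof}

\section{the quasi-isometry}

The flexibility of surfaces with boundary used here was exploited by
Behrstock and Neumann \cite{BN}, and a version with control along the boundary
is given in \cite{CM}.
In our case there is an explicit construction.

\begin{lemma}
There is a bi-Lipschitz homeomorphism $h:\widetilde\Sigma\to\widetilde{\Sigma'}$
whose restriction to the boundary covers the identification of
$\partial\Sigma$ with $\partial\Sigma'$.
\end{lemma}

\begin{proof}
Give $\Sigma$ a hyperbolic metric with geodesic boundary circles of equal length,
parametrized at constant speed.
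Then $\widetilde\Sigma=\widetilde{\Sigma'}$ is tiled by congruent right-angled hexagons,
whose sides are alternately seams and boundary arcs.
A boundary line has {\it colour\/} $i$ if it lies over $c_i$.

The hexagons on one side of a seam form a rooted binary tree.
We call the union of the first three a {\it block}.
It has one incoming seam, four outgoing seams and five boundary arcs.
The two outer arcs each have the length of a boundary circle of $\Sigma$.
If these have colours $i$ (on the left) and $j$ (on the right), and $k$ is the third colour,
then the five arcs have colours $i,j,k,i,j$, in order.
Attaching a further block along an outgoing seam inserts one more period into this sequence.
Thus the sequence of colours for a rooted union of blocks
depends only on $i$, $j$ and the number of blocks.

Let $\tau$ be a rooted union of five blocks, of which only the first meets the two outer lines.
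Let $\tau'$ consist of a block together with the next two blocks along each outer line.
Both polygons have 16 outgoing seams,
and the outer arcs of $\tau'$ are three times as long as those of $\tau$.
Choose an orientation preserving bi-Lipschitz homeomorphism $\tau\to\tau'$
which matches the incoming seams, is isometric on each seam and is affine on each boundary arc.

Cut $\widetilde\Sigma$ along one seam.
Each half may be tiled by copies of $\tau$, starting a new copy at every outgoing seam,
and likewise by copies of $\tau'$.
Mapping tiles to corresponding tiles gives a bi-Lipschitz homeomorphism $h_0$.
It preserves colours, by induction on the distance from the cut.
On each boundary line all but at most one of the arcs are outer arcs of tiles,
and $h_0$ stretches these by the factor 3.

Use coordinates on the boundary lines lifted from $\partial\Sigma$ in the domain
and from $\partial\Sigma'$ in the range.
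In these coordinates $h_0$ has slope 1 outside an interval of uniformly bounded length.
Hence for each line there is an integer $n$ such that $|h_0(t)-t-n|$ is bounded,
independently of the line.
Add collars to the surfaces, and extend $h_0$ by
\[
h(t,u)=((1-u)h_0(t)+u(t+n),u),\quad0\leq{u}\leq1.
\]
These extensions are uniformly bi-Lipschitz,
and are integer translations on the new boundary.
\end{proof}

\begin{lemma}
The universal covers $\widetilde{X}$ and $\widetilde{X'}$ are bi-Lipschitz homeomorphic.
\end{lemma}

\begin{proof}
The space $\widetilde{K}$ is a tree of copies of
$\widetilde{Y\cup{H}}$, $\widetilde{J}$ and $\widetilde\Sigma\times\mathbb{R}^2$,
glued along {\it tubes}, the lifts of the solid tori. Similarly for $\widetilde{K'}$.
A map between pieces of either of the first two kinds is {\it allowable\/}
if it covers the identity.
A map between pieces of the third kind is allowable if it is the composite of $h\times{id}$
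with covering transformations.
Allowable maps are uniformly bi-Lipschitz.
Each induces a bijection between the tubes of its domain and those of its range,
and covers the identity on these tubes and on the preimage of $\partial{K}$.

Suppose given a homeomorphism from a tube in a piece of $\widetilde{K}$
to a tube in a corresponding piece of $\widetilde{K'}$, which covers the identity.
It differs from the restriction of any allowable map by a covering transformation
of the second piece, and so it extends to an allowable map.
Working outwards from one piece, we obtain a homeomorphism
$\widetilde{K}\to\widetilde{K'}$ which is allowable on every piece.
This is bi-Lipschitz for the path metrics, and covers the identity of $\partial{K}$.
Hence it induces an isomorphism between the preimages of $L$,
and so between the Coxeter groups, and it carries mirrors to the corresponding mirrors.
Applying it in every chamber gives the required homeomorphism.
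\end{proof}

\section{a cubical model}

Our aim in this section is to compactify a model for the covering space $\widetilde{X}/F$.
A {\it strip of length $n$ along\/} a subcomplex $T$ of a cube complex
is a subcomplex $[0,n]\times[0,1]$ with $[0,n]\times\{0\}\subset{T}$.
The use of supports in the next proof adapts an idea used in \cite{Op} when $G$ is free.

\begin{lemma}
The group $\Gamma$ acts freely and cocompactly on a locally finite CAT(0) cube complex $U$.
There is a convex subcomplex $T$ of $U$ which is a tree, on which $F$ acts cocompactly,
and such that the strips along $T$ have bounded length.
\end{lemma}

\begin{proof}
In the construction of $K$ replace $Y\cup{H}$ by a wedge of circles $y_0,\dots,y_m$
of length $\ell$, replace $J$ by the square complex,
and replace $\Sigma\times\mathbb{T}^2$ by the product of a square torus with
a theta graph whose three arcs have length $\ell/2$.
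Join these by annuli, each made of $\ell$ squares.
The attaching cycles are locally convex.
Hence we obtain a finite non-positively curved cube complex with fundamental group $G$,
in which the wedge of circles is locally convex.
Let $C$ be its universal cover.

Let $T$ be the minimal $F$-invariant subtree of the universal cover of the wedge.
This is convex in $C$.
Since $F$ is generated by the elements $y_jy_0^{-1}$,
the elements of $F*\langle{y_0}\rangle$ which lie in $T$ have exponent sum 0 or 1.
Thus $T$ meets each line lying over a circle $y_j$ in a segment of length at most $\ell$.
A strip along $T$ in $C$ lies over one of the annuli, and so has length at most $\ell$.

The group $G$ acts freely on $\widehat{S}$, with finitely many orbits.
Choose an equivariant map from $\widehat{S}$ to the vertices of $C$.
For $s\in\widehat{S}$ let the {\it support\/} $C_s$ be the smallest convex subcomplex
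containing the images of $s$ and its neighbours in $\widehat{L}$.
The supports form a locally finite family of finite complexes, of bounded diameter.
If $\sigma$ is a simplex of $\widehat{L}$ then $C_\sigma=\bigcap_{s\in\sigma}C_s$
is convex and nonempty.
Let $C_\emptyset=C$.

Let $\Delta$ be the Davis complex of $W$.
This is a contractible cube complex with vertex set $W$, and with a cube $[wW_\sigma]$
for each coset of each finite special subgroup $W_\sigma$.
Let
\[
U=\bigcup_{w,\sigma}C_\sigma\times[wW_\sigma]\subset{C}\times\Delta.
\]
This is locally finite, and is invariant under $W\rtimes{G}$, where $W$ acts trivially on $C$.
The action on the vertices is free, with finitely many orbits.
Hence $\Gamma$ acts properly and cocompactly, and freely since it is torsion free.
As $U$ is a complex of contractible spaces $C_\sigma$ over $\Delta$ it is contractible.

The link of a vertex $(x,w)$ has a vertex for each edge of $C$ at $x$,
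and one for each $s$ with $x\in{C_s}$.
Suppose that a set of such vertices is pairwise adjacent.
Then the edges span a cube of $C$, and the generators span a simplex $\sigma$ of $\widehat{L}$.
Each of the edges lies in $C_\sigma$, and so the cube does too, by convexity.
Thus the links are flag complexes, and $U$ is CAT(0).
The links of $C\times\{1\}$ are full subcomplexes,
so $C\times\{1\}$ and $T=T\times\{1\}$ are convex in $U$.

A strip along $T$ in $U$ either lies in $C\times\{1\}$
or is the product of a segment in some support $C_s$ with an edge of $\Delta$.
In either case its length is bounded.
\end{proof}

Let $\overline{U}=U\cup\partial{U}$ be the visual compactification,
and let $\Lambda=\partial{T}$. Let
\[
R=U/F,\quad\overline{R}=(\overline{U}\setminus\Lambda)/F
\quad\mathrm{and}\quad{B}=\overline{R}\setminus{R}.
\]
The first half of the next proof is a familiar argument
with strongly separated hyperplanes (cf.\ \cite{CS}).

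\begin{lemma}
The space $\overline{R}$ is compact, metrizable and finite dimensional,
and $R$ is a dense open subset.
If $r>0$ then each neighbourhood $O$ of a point of $B$ contains a neighbourhood $O'$ such that
$O'\setminus{B}$ is contractible in $O\setminus{B}$,
and its $r$-neighbourhood in $R$ is contained in $O$.
\end{lemma}

\begin{proof}
Since $T$ is a convex tree, the hyperplanes dual to its edges are disjoint.
Suppose that some hyperplane $\mathfrak{h}$ crosses two of them.
Then $\mathfrak{h}$ misses $T$.
Any hyperplane separating $\mathfrak{h}$ from $T$ also crosses both,
so we may assume that there is none.
The carrier of $\mathfrak{h}$ then meets $T$.
By the Helly property it contains the midpoints of both edges,
and hence the segment between them.
This segment is a side of a strip.
Thus there is an integer $n$ such that no hyperplane crosses two hyperplanes
which meet $T$ at points at least $n$ apart.

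Let $p:U\to{T}$ be the gate projection.
This is $F$-equivariant and does not increase distances,
and the hyperplanes meeting $T$ are the preimages of the midpoints of its edges.
Suppose that $d(p(y),p(y'))\geq2n+2$.
Then the geodesic $[y,y']$ crosses, in order,
three hyperplanes $\mathfrak{h}_1,\mathfrak{h}_2,\mathfrak{h}_3$
which meet $T$ at intervals of $n$.
Let $z$ be the point where it meets $\mathfrak{h}_2$.
A hyperplane separating $z$ from $T$ would cross $\mathfrak{h}_2$,
and so would miss $\mathfrak{h}_1$ and $\mathfrak{h}_3$.
These would lie on the same side of it as $T$, and the geodesic would cross it twice.
Hence there is no such hyperplane, and the smallest cube containing $z$ meets $T$.
Thus $[y,y']$ passes within $\delta=\sqrt{\dim{U}}$ of $T$.

Fix $o\in{T}$, and let $\xi\in\partial{U}\setminus\Lambda$.
The distance to $T$ is a convex function on the ray from $o$ to $\xi$,
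which vanishes at $o$ but not identically.
Hence it exceeds $\delta+1$ at some time $t_0$.
If $y\in{U}$ is close enough to $\xi$ then $[o,y]$ is further than $\delta$ from $T$
at time $t_0$, and so at all later times.
By the previous paragraph, $d(o,p(y))\leq{t_0}+2n+2$.
Thus every compact subset of $\overline{U}\setminus\Lambda$
has a neighbourhood whose intersection with $U$ has bounded image under $p$.
As $F$ acts properly on $T$ it acts properly, and hence freely,
on $\overline{U}\setminus\Lambda$.

Let $T_0$ be a finite subtree whose translates cover $T$.
If a sequence $z_i$ in $U$ converges to $\eta\in\Lambda$ then the geodesics $[o,z_i]$
eventually cross any given hyperplane which separates $o$ from $\eta$,
and so the sequence $p(z_i)$ is unbounded.
Hence the closure of $p^{-1}(T_0)$ in $\overline{U}$ misses $\Lambda$.
Its translates cover $\overline{U}\setminus\Lambda$, since $p$ is bounded near each point of this set.
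Therefore $\overline{R}$ is compact and metrizable, and is locally homeomorphic to $\overline{U}$.

Finally, $\overline{U}$ is finite dimensional \cite{Sw}.
The assertions about neighbourhoods hold in $\overline{U}$,
by convexity of the metric and geodesic retraction towards $o$,
and they pass to the quotient.
\end{proof}

\section{gluing at infinity}

A map $g:Q\to{R}$ is a {\it bounded equivalence\/} if it is proper and
has a homotopy inverse $g'$, with homotopies $gg'\simeq{id}$ and $g'g\simeq{id}$
whose tracks have uniformly bounded diameter, as measured in $R$.
Let $\Gamma_0$ have finite index in $\Gamma$, so that $F\leq\Gamma_0$.
Any compact aspherical ENR with fundamental group $\Gamma_0$
is homotopy equivalent to $U/\Gamma_0$.
On lifting the maps and homotopies, we see that its covering space with group $F$
has a bounded equivalence to $R$.

\begin{lemma}
There is a bounded equivalence $Y\cup_NZ\to{R}$,
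where $Z$ is an orientable $4$-manifold with boundary $N$
and the inclusion of $N$ into $Z$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The preimage in $\widetilde{X}$ of the copies of $Y$ in $X$
is a disjoint union of copies of $\widetilde{Y}$.
One of these, the {\it central\/} copy, is preserved by $F$.
We claim that $F$ permutes the others freely.

If $f\in{F}$ preserves a chamber $w\widetilde{K}$ with $w\not=1$
then it preserves the finite, nonempty set of generators which occur in the reduced words for $w$.
Since $F$ is torsion free and acts freely on $\widehat{S}$, we have $f=1$.
If $f$ preserves two pieces of the tree of spaces $\widetilde{K}$
then it is conjugate in $F*\langle{y_0}\rangle$ to a power of some $y_j$.
As it has exponent sum 0, we again have $f=1$.
The remaining copies of $\widetilde{Y}$ lie in the central piece $\widetilde{Y\cup{H}}$,
and here the claim holds because the free factor $F$ is malnormal in $F*\langle{y_0}\rangle$.

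Thus $\widetilde{X}/F=Y\cup_NZ_0$,
where $Z_0$ is the union of a 4-manifold with copies of $\widetilde{Y}$.
Now $\widetilde{X}$ is built from the central copy of $\widetilde{Y}$ and its collar
by successively attaching contractible complexes along contractible subcomplexes.
(We first complete $\widetilde{Y\cup{H}}$, attaching along discs,
then $\widetilde{K}$, attaching along tubes,
and then add the other chambers in order of length.)
None of the attaching sets meets the central copy.
Hence the inclusion of $N$ into $Z_0$ is covered by a homotopy equivalence of free $F$-complexes,
and so is a homotopy equivalence.

Let $Z$ be obtained by replacing each copy of $\widetilde{Y}$ in $Z_0$ by $\widetilde{E}$.
This is a 4-manifold which deformation retracts onto its boundary $N$, and so it is orientable.
The homotopy equivalence $E\simeq{Y_\phi}$ {\it rel\/} $N_\phi$ lifts to give
a proper homotopy equivalence $Y\cup_NZ\to\widetilde{X}/F$.
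The tracks of the homotopies are bounded, since $E$ and $Y_\phi$ are compact.
We compose this map with a bounded equivalence $\widetilde{X}/F\to{R}$.
\end{proof}

\begin{lemma}
Let $Q$ be an ENR and $g:Q\to{R}$ a bounded equivalence.
Then there is a compact ENR $\overline{Q}=Q\cup{B}$ in which $B$ is a $\mathcal{Z}$-set,
and $g$ extends by the identity of $B$ to a homotopy equivalence $\overline{Q}\to\overline{R}$.
\end{lemma}

\begin{proof}
Let $r$ bound the diameters of the tracks, and let $Q\cup\{\infty\}$ be the one-point compactification.
Let $\overline{Q}$ be the closure of the graph of $g$ in $(Q\cup\{\infty\})\times\overline{R}$.
Since $g$ is proper and has $r$-dense image, $\overline{Q}$ is the union of the graph
with $\{\infty\}\times{B}$, by Lemma 6.
It is finite dimensional, by the countable sum theorem.
The preimages of the neighbourhoods of $b\in{B}$ in $\overline{R}$
form a neighbourhood basis for $b$ in $\overline{Q}$.

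Given such a neighbourhood $O$, apply Lemma 6 twice, to obtain $O''\subset{O'}\subset{O}$.
The inclusion of $g^{-1}(O'')$ into $g^{-1}(O)$ is homotopic to the restriction of $g'g$.
This factors through the inclusion of $O''\setminus{B}$ into $O'\setminus{B}$,
and so is null-homotopic.
Hence the $\mathcal{Z}$-set criterion applies.
The same argument applies to the identity of $R$.
Thus $Q\to\overline{Q}$ and $R\to\overline{R}$ are homotopy equivalences,
and the last assertion follows.
\end{proof}

The next lemma is a 4-dimensional form of part of the gluing theorem of \cite{AG}.

\begin{lemma}
Let $A=A_1\cup{A_2}$, where $A_1$ and $A_2$ are compact ENRs
and $B=A_1\cap{A_2}$ is a $\mathcal{Z}$-set in each.
Suppose that $A_1\setminus{B}$ is an orientable $4$-manifold with compact boundary.
Then $A$ is an ENR, and has the local homology of $\mathbb{R}^4$ at each point of $B$.
\end{lemma}

\begin{proof}
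Let $b\in{B}$, and let $O$ be a neighbourhood of $b$ in $A$.
An arbitrarily small homotopy moves $A_i$ into a compact set which misses $b$.
Hence the homomorphism
\[
H_*(A_i,A_i\setminus{O})\to{H_*(A_i,A_i\setminus{O'})}\tag{$*$}
\]
is zero for all small enough neighbourhoods $O'$ of $b$.
In particular, we have $H_*(A_i,A_i\setminus\{b\})=0$.

Now let $O$ run through the compact neighbourhoods of $b$
which miss the boundary of $A_1\setminus{B}$, and let $O_i=O\cap{A_i}$.
Excision in \v{C}ech cohomology, duality in $A_1\setminus{B}$ and the $\mathcal{Z}$-set condition
give isomorphisms
\[
\check{H}^k(O,O_2)\cong\check{H}^k(O_1,O\cap{B})\cong\check{H}^k_c(O_1\setminus{B})
\cong{H_{4-k}(A_1,A_1\setminus{O})},
\]
which are natural in $O$.
By $(*)$, each of these groups maps to zero on passing to a small enough neighbourhood.
So does the reduced cohomology of $O_i$, since $A_i$ is locally contractible.
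The exact sequences of the pairs $(O,O_2)$ and $(O_1,O\cap{B})$
show that the same is true of the reduced cohomology of $O$ and of $O\cap{B}$.
Thus $A$ and $B$ are cohomologically locally connected.
In particular, they are locally connected compact metric spaces,
and so in each of them nearby points are joined by small paths.

Let $\alpha$ be a small loop in $A$.
If it lies in $A_2$ it bounds a small disc.
Otherwise, $\alpha^{-1}(A_2\setminus{B})$ is a countable union of open intervals,
and the diameters of their images tend to 0.
The ends of each of these arcs may be joined by a small path in $B$,
and the arc is homotopic {\it rel\/} ends to this path by a small homotopy in $A_2$.
We may choose these so that their diameters also tend to 0.
Together they give a small homotopy of $\alpha$ into $A_1$, where it bounds a small disc.
Hence $A$ is locally 1-connected, and so is an ENR, by the local Hurewicz theorem.

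The local homology of an ENR at a point is the direct limit of the
Borel--Moore homology of its open neighbourhoods.
If $O$ is a small open neighbourhood of $b$, and $O_i=O\cap{A_i}$,
there is an exact sequence
\[
\dots\to{H_k^{BM}(O_2)}\to{H_k^{BM}(O)}\to{H_k^{BM}(O_1\setminus{B})}\to\cdots.
\]
The first term has limit $H_k(A_2,A_2\setminus\{b\})=0$.
The third is $H^{4-k}(O_1\setminus{B})\cong{H^{4-k}(O_1)}$, by duality.
Since $A_1$ is locally contractible, its limit is $\mathbb{Z}$ if $k=4$ and is 0 otherwise.
\end{proof}

We can now assemble the pieces.

\begin{theorem}
The finite complex $X$ is an aspherical $PD_4$-complex,
and its fundamental group $\Gamma$ has the following properties:
\begin{enumerate}
\item
$\Gamma$ acts freely and cocompactly on a CAT(0) cube complex;
\item
$\Gamma$ is quasi-isometric to the fundamental group of a closed aspherical smooth $4$-manifold;
\item
no subgroup of finite index in $\Gamma$ is the fundamental group of a closed aspherical manifold,
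or of a closed aspherical ENR homology manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is in Lemma 5, and (2) follows from Lemmas 2 and 4.
These two lemmas also show that
$H^*(\Gamma;\mathbb{Z}[\Gamma])=H^*_c(\widetilde{X})\cong{H^*_c(\widetilde{X'})}$
is $\mathbb{Z}$, concentrated in degree 4.
Thus $\Gamma$ is a $PD_4$-group and $X$ is a $PD_4$-complex.

Suppose that a subgroup of finite index in $\Gamma$ is the group of
a closed aspherical ENR homology manifold $M$.
Then $M$ has dimension 4, and $F\leq\pi_1(M)$, by Lemma 2.
The covering space $V=\widetilde{M}/F$ has a bounded equivalence to $R$.
It is not compact, since $F$ is not a $PD_4$-group, and so $B$ is nonempty.
Apply Lemma 8 to $V$ and to the space $Y\cup_NZ$ of Lemma 7.
The closure $\overline{Z}=Z\cup{B}$ of $Z$ is a compact ENR with $\mathcal{Z}$-set $B$,
as these are local conditions.
Let
\[
A=\overline{Z}\cup_B\overline{V}.
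\]
By Lemma 9 this is a compact connected ENR, and $A\setminus{N}$ is a homology 4-manifold.
The two maps to $\overline{R}$ agree on $B$, and so define a map $f:A\to\overline{R}$,
whose restriction to $\overline{V}$ is a homotopy equivalence.

If $\mathcal{M}$ is any local coefficient system on $A$ then
\[
H^k(A,\overline{V};\mathcal{M})\cong{H^k_c(Z;\mathcal{M})}\cong{H_{4-k}(Z,N;\mathcal{M})}=0,
\]
for all $k$, by Lefschetz duality and Lemma 7.
Take $\mathcal{M}$ to be the permutation module on the cosets of the image of
$\pi_1(\overline{V})$ in $\pi_1(A)$.
Since $H^0(A;\mathcal{M})=H^0(\overline{V};\mathcal{M})$,
the trivial coset is fixed by $\pi_1(A)$.
Thus $\pi_1(\overline{V})\to\pi_1(A)$ is onto.
It is also injective, as we see on composing with $f$.
Since the inclusion of $\overline{V}$ into $A$ induces isomorphisms on $\pi_1$
and on cohomology with all local coefficients, it is a homotopy equivalence.
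Therefore so is $f$.

The composite $Y\subset{Y\cup_NZ}\to\overline{R}$ is a homotopy equivalence too,
and it agrees with $f$ on $N$.
Hence there is a homotopy equivalence $A\to{Y}$
whose restriction to $N$ is homotopic to the inclusion.
As $N$ has a collar, we may assume that it is the identity on $N$.
Quinn's Theorem now gives a filling of $(Y,N)$, contrary to Lemma 1.
This proves (3).
\end{proof}

The conclusion is not changed by allowing orbifolds.
By the group of a closed aspherical orbifold we mean a group which acts
smoothly, effectively, properly and cocompactly on a contractible manifold without boundary.

\begin{cor}
Neither the class of groups of closed aspherical $4$-manifolds (smooth or topological)
nor the class of groups of closed aspherical $4$-orbifolds is quasi-isometrically rigid.
\end{cor}

\begin{proof}
The group $\Gamma$ is quasi-isometric to a group which lies in each of these classes.
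Torsion free groups which are virtually isomorphic have isomorphic subgroups of finite index,
so the assertion for manifolds follows from Theorem 10.

If $\Gamma$ were virtually isomorphic to an orbifold group
there would be a group $\pi$, acting as above on a contractible manifold $\Omega$,
with a finite normal subgroup $\nu$ such that $\pi/\nu$ is isomorphic to
a subgroup of finite index in $\Gamma$.
Suppose that $g\in\nu$ has prime order $q$.
Its centralizer $\kappa$ has finite index in $\pi$,
and so acts properly and cocompactly both on $\Omega$ and on the submanifold $\Omega^g$ of fixed points.
The latter is $\mathbb{F}_q$-acyclic, by Smith theory. Hence
\[
H^*_c(\Omega^g;\mathbb{F}_q)\cong{H^*(\kappa;\mathbb{F}_q[\kappa])}\cong{H^*_c(\Omega;\mathbb{F}_q)}.
\]
Thus $\Omega^g$ has the same dimension as $\Omega$, and so $g$ acts trivially, which is impossible.
Therefore $\nu=1$.
But then $\pi$ is torsion free and $\Omega/\pi$ is a closed aspherical manifold,
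contradicting Theorem 10.
\end{proof}

Our argument depends on the failure of residual finiteness in $\Gamma$.
Is there a residually finite group with properties (2) and (3) of Theorem 10?

\end{document}
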